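\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\oP}{\overline{P}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}
\title{Exceptional quadratic points on modular curves of prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Box determined the exceptional quadratic points, those not coming from $X_0(N)^+(\Q)$, on the modular curves $X_0(N)$ of genus at most 5 and positive Mordell--Weil rank. Later authors reached all prime levels up to 131. We treat every prime level: $X_0(p)$ has an exceptional quadratic point if and only if $p\leq 43$ or $p=73$. For all other $p$, an elliptic curve with a $p$-isogeny over a quadratic field is therefore a $\Q$-curve.

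The tools are a formal immersion criterion in characteristic $p$, which suffices for $p<50000$, and an explicit inequality for N\'eron--Tate heights, which covers the remaining primes.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime, $w$ the Atkin--Lehner involution of $X_0(p)$, and $X_0(p)^+$ the quotient by $w$. Mazur \cite{mazur78} found the rational points on $X_0(p)$ for all $p$. Quadratic points have been determined only one level at a time. Bruin and Najman \cite{bn} and Ozman and Siksek \cite{os} treated curves of small genus with finite Mordell--Weil group, and Box \cite{box} treated those of genus at most 5 with infinite Mordell--Weil group. Further levels were added in \cite{nv}, \cite{akmnov} and \cite{nn}. These papers cover all primes $p\leq 131$.

Following Box, we call a quadratic point $P$ \emph{exceptional} if it does not come from $X_0(p)^+(\Q)$, that is, if its conjugate $\oP$ differs from $wP$. Box found such points for $p=37$, $43$ and $73$.

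Much less is known for general $p$. Banwait and Derickx \cite{bd} bound $p$ for five of the nine possible signatures of the isogeny, and for a sixth under GRH. Parent \cite{parent18} bounds the height of exceptional points by $O(p^5\log p)$, assuming Brumer's conjecture. Turcas \cite{turcas} shows that the Bombieri--Lang conjecture excludes non-CM quadratic points for large $p$. He also reports an announcement by Alp\"oge, with proofs not yet released, which would exclude them for $p>16\cdot 2^{2^{2^{20}}}$.

In this paper we show unconditionally that Box's points on $X_0(73)$ are the last exceptional ones.

\begin{theorem}[Main theorem]\label{main}
The curve $X_0(p)$ has an exceptional quadratic point if and only if $p\leq 43$ or $p=73$. For every other prime, all quadratic points on $X_0(p)$ come from $X_0(p)^+(\Q)$.
\end{theorem}

So \cite{bn} and \cite{box} describe all exceptional points of prime level in genus at least 2.

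\begin{corollary}\label{cor}
Let $E$ be an elliptic curve over a quadratic field $K$ with a cyclic $K$-isogeny of degree $N$. If $N$ has a prime factor $p\geq 47$ with $p\neq 73$, then $E$ is a $\Q$-curve. If $E$ has no CM, then $N$ has at most one such prime factor, counted with multiplicity.
\end{corollary}

We do not determine $X_0(p)^+(\Q)$, so we do not prove the quadratic isogenies conjecture of \cite{akmnov}. At prime level, Theorem \ref{main} makes that conjecture equivalent to Elkies' conjecture on $X_0(p)^+(\Q)$. It also gives all quadratic points whenever $X_0(p)^+(\Q)$ is known. For example, if $X_0(p)^+$ has genus 4, 5 or 6, then by \cite{aabcckw} non-CM quadratic points exist only for $p=137$ and $311$.

In Sections \ref{method}--\ref{results} we map $X_0(p)$ to its winding quotient and reduce modulo $p$. This follows the approach of Momose \cite{momose} and Parent \cite{parent05} to rational points on $X_0(p^r)^+$; the use of Gross vectors is due to Parent (see also \cite{bpr}). One reduction type survives, and only for $p>50000$. In Section \ref{heights} we express the vanishing of $P+\oP$ in the winding quotient as an identity between intersection numbers, and show that the self-intersection of $P$ outweighs all other terms. As in Mumford's gap principle, the bounds come from positivity of local intersections. We use the local computations of Gross and Zagier \cite{gz} and Kudla's Green functions \cite{kudla}, whose modularity on a product of modular curves was studied by Berndt and K\"uhn \cite{bk}. Certain $\Q$-curves need a separate argument, given in Section \ref{special}.

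We rely on published machine computations for $p\leq 131$ and on \cite[Table 1]{bd}. The new computations are small enough to do by hand.

\section{The winding quotient and reduction at $p$}\label{method}

Unless stated otherwise, $p\geq 137$. Let $P=(E,C)$ be a quadratic point on $X=X_0(p)$, defined over $K$. Put $Z=P+\oP$, and write $x^\dagger=w\overline{x}$ for $x\in X(K)$. We must show that $P=P^\dagger$.

\subsection{The winding quotient}
Let $J=J_0(p)$, and let $\mathbb{T}$ be its Hecke algebra. Let $I_e\subset\mathbb{T}$ be the annihilator of the newforms $f$ with $L(f,1)\neq 0$, and put $J_e=J/I_eJ$. Then $w=-1$ on $J_e$, so the image of $P-P^\dagger$ in $J_e$ is rational.

\begin{theorem}\label{known}
\begin{enumerate}
\item[(i)] (Kolyvagin--Logachev \cite{kl}.) The group $J_e(\Q)$ is finite.
\item[(ii)] (Emerton \cite[Theorem 4.13]{emerton}, for the saturated ideal $I_e$.) The rational torsion of $J_e$ injects into its component group at $p$, and the component group of $J$ surjects onto that of $J_e$.
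\end{enumerate}
\end{theorem}

\subsection{Precise formulation}
Fix an embedding $\overline{\Q}\to\overline{\Q}_p$, and work over a finite extension of $\Q_p$ with ramification index $e$. Let $\cS$ be the set of supersingular invariants. The special fibre of the regular model of $X$ has two main components $C_\infty$ and $C_0$, containing the cusps $\infty$ and $0$, with coordinates $j(E)$ and $j(E/C)$. They are joined by one chain for each $a\in\cS$. The chain has length $3e$ if $a=0$, length $2e$ if $a=1728$, and length $e$ otherwise.

Define the \emph{position} $\nu(x)$ of a point to be $0$ on $C_0$, $1$ on $C_\infty$, and linear along the chains. Then $\nu(wx)=1-\nu(x)$, and $w$ sends the chain $a$ to the chain $a^p$. Let $\widetilde{\jmath}(x)$ be the coordinate of the reduction of $x$ if it lies on $C_0$ or $C_\infty$, and the label of its chain otherwise.

The identity component of the reduction of $J$ is a torus. Its characters $\chi_v$ are indexed by the cycles in the dual graph, that is, by the vectors $v=\sum v_a[a]$ in the degree zero part $M$ of $\Z[\cS]$. Put $M_e=M[I_e]$. Its elements are Frobenius-invariant, since $w$ acts on $M$ as minus Frobenius. Write $U_v(j)=\prod_a(j-a)^{v_a}$.

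\begin{lemma}\label{characters}
Let $v\in M_e$.
\begin{enumerate}
\item[(i)] If $x$ and $x'$ reduce to the same component, then $\chi_v(x-x')=U(x)/U(x')$. Here $U=U_v$ on $C_\infty$ and $U=U_v^{-1}$ on $C_0$. On a component of the chain $a$ we have $U=z^{v_a}$, for a coordinate $z$ whose zero and pole are the two nodes.
\item[(ii)] Let $D=\sum n_xx$ satisfy $\sum n_x=\sum n_x\nu(x)=0$, and suppose the sum of $n_x\nu(x)$ over each chain is an integer. Then $D$ reduces to the identity component. If each chain met by $D$ has $a\in\F_p$ and $v_a=0$, then
\[
\chi_v(D)=\prod_j U_v(j)^{m_j},\qquad m_j=\sum_{\widetilde{\jmath}(x)=j}n_x(2\nu(x)-1).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
A line bundle of degree zero on every component is trivial on each, and $\chi_v$ is the product of the gluing constants around $v$. This gives (i). For (ii), add a vertical divisor supported inside the chains to make the degree zero on all their components. The part of $D$ in a chain is then replaced by $\sum n_x\nu(x)$ times its node on $C_\infty$, plus $\sum n_x(1-\nu(x))$ times its node on $C_0$. The cycle $v$ avoids these chains, so the computation in (i) applies.
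\end{proof}

\begin{proposition}\label{criterion}
\begin{enumerate}
\item[(i)] Suppose a degree zero divisor $D$ has rational image in $J_e$ and reduces to the identity component. Then this image is zero, and $\chi_v(D)=1$ for all $v\in M_e$.
\item[(ii)] Suppose $P$ and $P^\dagger$ reduce to the same component, and the functions $U$ for $v\in M_e$ embed this component, minus its nodes, in a torus. Then $P=P^\dagger$.
\end{enumerate}
\end{proposition}
\begin{proof}
The image is zero by Theorem \ref{known}. Surjectivity on component groups means that the character group of the torus of $J_e$ is saturated in $M$, so it equals $M_e$. This proves (i).

In (ii), part (i) shows that $P$ and $P^\dagger$ have the same image in $J_e$ and the same reduction. The map to the N\'eron model of $J_e$ is a formal immersion at this reduction, so the two points coincide.
\end{proof}

\section{The input}

\subsection{Gross vectors}
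Let $\cG\subset\Z[\cS]$ be the Hecke module of vectors whose $f$-component vanishes whenever $L(f,1)=0$. Its degree zero part is $M_e$. Let $H_D$ be the class polynomial of discriminant $D<0$. If $p$ does not split in $\Q(\sqrt D)$, let $e_D\in\Z[\cS]$ be the divisor of zeros of $H_D$ modulo $p$.

By the formula of Waldspurger and Gross \cite{waldspurger}, \cite{gross}, we have $e_D\in\cG$; see \cite[Section 4.1]{bpr}. Non-maximal orders are reached by Hecke operators. In particular $\cG$ contains
\[
e_F=\sum_{a\in\cS\cap\F_p}[a]=\tfrac12(e_{-4p}+e_{-p}),
\]
where $e_{-p}=0$ if $p\equiv1\pmod 4$.

\subsection{The main components}

\begin{lemma}\label{line}
If $p\not\equiv1\pmod{12}$ or $p<50000$, then the functions $U_v$ with $v\in M_e$ embed $\mathbb{P}^1\setminus\cS$.
\end{lemma}
\begin{proof}
It suffices to find two distinct linear polynomials, or three linearly independent quadratic polynomials, among the reductions of $H_D$ and $H_D^2$ with $p$ inert in $\Q(\sqrt D)$.

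If $p$ is inert in $\Q(\sqrt{-3})$, $\Q(i)$ or $\Q(\sqrt{-7})$, use $D=-3,-12$, or $D=-4,-16$, or $D=-7,-28$. The corresponding differences of $j$-invariants have no prime factor above 13. So assume that $p$ splits in these three fields and that $p<50000$.

If $(5/p)=-1$, use
\[
H_{-15}-H_{-20}=5^2\,11^2\cdot13\cdot37\,(j+385),\qquad
H_{-35}-H_{-20}=2^7\,5^2\cdot19\cdot37\cdot53\,(j-1120).
\]
If $(2/p)=-1$, use
\[
H_{-8}^2-H_{-24}=2^{11}\,13\,(181j-548608),\qquad
H_{-8}^2-H_{-32}=2^4\,5^3\,7^2\,13\,(41j-9500).
\]
Up to sign, the resultants of the linear factors are $5\cdot7\cdot43$ and $2^2\cdot3\cdot13\cdot37\cdot59\cdot61$.

Otherwise $p$ is a square modulo $840$, so $p\geq1009$. The differences of the $j$-invariants of discriminants $-11,-19,-43,-67,-163$ have no prime factor above $433$, so we are done if $p$ is inert in two of these fields. Sieving the six square classes modulo $840$ leaves fourteen primes below $50000$:
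\[
\begin{array}{ll}
p & -D\\ \hline
1201,\ 20521,\ 31081,\ 41161 & 11,\ 88,\ 99\\
2689,\ 12049 & 19,\ 52,\ 91\\
9241,\ 16921 & 43,\ 52,\ 91\\
26161,\ 38329 & 67,\ 52,\ 91\\
21961 & 67,\ 51,\ 187\\
35281 & 163,\ 51,\ 187\\
48409 & 43,\ 51,\ 187\\
49921 & 19,\ 115,\ 123
\end{array}
\]
In each row $p$ is inert for the three discriminants $D_1,D_2,D_3$, and the coefficient matrix of $H_{D_1}^2,H_{D_2},H_{D_3}$ has non-zero determinant modulo $p$.
\end{proof}

\subsection{The chains}

\begin{lemma}\label{chain}
For each $a\in\cS\cap\F_p$ there is a $v\in M_e$ with $v_a=1$.
\end{lemma}
\begin{proof}
If $[b]\in\cG$ for some $b\neq a$, take $v=e_F-(\deg e_F)[b]$. We may therefore assume that $p$ splits in $\Q(\sqrt{-3})$, $\Q(i)$ and $\Q(\sqrt{-7})$. We may also assume that $a=8000$, the root of $H_{-8}$, if $p\equiv5\pmod8$. We find one vector with $v_a=-2$ and one with $v_a$ odd.

A curve over $\F_p$ with invariant $a$ has $p+1\equiv2\pmod4$ points. So it has one rational subgroup of order 2 and two conjugate ones. If the quotients by the latter had invariants in $\F_p$, the curve would have a cyclic endomorphism of degree 4, of discriminant $-7$, $-12$, $-15$ or $-16$. Only $-15$ can be inert. But then $(5/p)=-1$, and $H_{-15}$ has no root in $\F_p$. Hence $v=(T_2-3)e_F$ has $v_a=-2$.

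Let $q\equiv3\pmod4$ be a prime with $(-q/p)=-1$, so that $\deg e_{-q}$ is odd. If $p\equiv1\pmod8$, the Eisenstein vector $\mathbf 1=\sum_{b\in\cS}[b]\in\cG$ has even degree $(p-1)/12$. Then $v=(\deg e_{-q})\mathbf 1-(\deg\mathbf 1)e_{-q}$ has $v_a$ odd.

If $p\equiv5\pmod8$, we can choose $q<p/2$. Indeed, the class number of $-4p$ exceeds 2, so the non-principal genus contains a reduced form with both outer coefficients between $3$ and $p/2$. One of them is $3$ modulo $4$, and has a suitable prime factor $q$. By \cite{gzsing}, the primes dividing $H_{-q}(8000)$ are at most $2q<p$. So $v=(\deg e_{-q})[8000]-e_{-q}$ has $v_a$ odd.
\end{proof}

\section{Results of reduction modulo $p$}\label{results}

\begin{proposition}\label{balanced}
We have $\nu(P)+\nu(\oP)=1$.
\end{proposition}
\begin{proof}
Let $\lambda$ be the Galois character on $C$. It is standard that $\lambda^{12}$ is unramified outside $p$. The position $\nu(P)$ is the normalised valuation of the Oort--Tate parameter of $C$. So on inertia at our place, $\lambda^{12}$ is the $12\nu(P)$-th power of the cyclotomic character. Hence $\lambda^{12}((m))=m^{T}$ for integers $m$ prime to $p$, where $T=12(\nu(P)+\nu(\oP))$.

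This $T$ is the trace of the signature in the sense of \cite{bd}. By \cite[Table 1]{bd}, for $p>73$ it is $6$, $12$ or $18$. After replacing $P$ by $wP$ if necessary, we must exclude $T=6$.

Suppose $T=6$. The chain lengths force $p\equiv3\pmod4$ and leave two cases, up to conjugation. Either $p$ ramifies and both points have position $1/4$ on the chain $1728$, or $p$ splits, $\nu(P)=0$, and $\oP$ has position $1/2$ on that chain. In both cases Lemma \ref{characters} and Proposition \ref{criterion} apply to $D_0=2Z-3(0)-(\infty)$.

Put $v'=e_{-36}-2e_{-16}$ and $v''=e_{-64}-2e_{-16}$. We have $H_{-16}=j-287496$ and
\begin{equation}\label{polys}
\begin{aligned}
H_{-16}^2-H_{-36}&=2^4\,3^2\,7^3\,19\,(163j+1996500),\\
H_{-16}^2-H_{-64}&=2^3\,3^7\,7^2\,19\,(5048j+457353).
\end{aligned}
\end{equation}
Note that $H_D(1728)\not\equiv0\pmod p$ for $-D=3,12,16,27,36,64$.

In the ramified case we obtain $U_{v''}(1728)^2=1$. As $U_{v''}(1728)=-11^4/8$, the prime $p$ divides the prime $14633$ or the number $3\cdot19\cdot257$. This contradicts $p\equiv3\pmod4$. We treat the split case in three steps.

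\emph{Step 1: $p\equiv3\pmod8$.} At a prime $\mathfrak q\mid2$, the value of $\lambda$ on Frobenius is $\pm1$, $\pm N\mathfrak q$, or a root of $X^2-aX+N\mathfrak q$ with $a\in\Z$ and $a^2\leq4N\mathfrak q$ (see \cite{bd}). Put $\alpha=(1+\sqrt{-7})/2$ and $\alpha'=(1+\sqrt{-15})/2$. Then $2^6=\lambda^{12}((2))$ is congruent, modulo a prime above $p$, to one of
\[
1,\ \pm2^6,\ \pm2^{12},\ \pm2^{18},\ 2^{24},\ \alpha^{12},\ \pm2^6\alpha^{12},\ 2^{12}\alpha^{12},\ \alpha^{24},\ \alpha'^{12}.
\]
The traces of $\alpha^{12}$, $\alpha^{24}$ and $\alpha'^{12}$ are $-47$, $-5983$ and $-8143$. The only primes above $131$ dividing the norm of a non-zero difference are $241$ and $379$. The value $2^6$ itself occurs only when $\lambda$ sends some Frobenius to a root of $X^2+2$. As $p\equiv3\pmod4$, both alternatives give $p\equiv3\pmod8$.

\emph{Step 2: $P$ reduces to the cusp $0$.} Suppose that $j=\widetilde{\jmath}(P)$ is finite. If $p\equiv2\pmod3$, apply the vectors $e_{-12}-e_{-3}$ and $e_{-27}-e_{-3}$ to $D_0$. This gives $2j=54000=-12288000$ in $\F_p$, which is false.

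If $p\equiv1\pmod3$, let $Z'$ be the rational divisor of fixed points of $w$ of discriminant $-p$, and let $k$ be its odd degree. These points have position $1/2$. Their invariants lie in $\F_p$, and each occurs an even number of times, except for $1728$ \cite{elkies}. They belong to curves with full 2-torsion over $\F_p$, so they are of the form $1728$ plus a square.

Now $2$ and $3$ are non-squares modulo $p$. Hence $H_{-36}$ and $H_{-64}$ have no root in $\F_p$, and $287496-1728=2^3\,3^6\,7^2$ is a non-square. So $v'$ and $v''$ vanish on the chains met by $Z'$. Applying them to $Z-Z'+\frac{k-3}2(0)+\frac{k-1}2(\infty)$ gives $U_{v'}(j)=U_{v''}(j)=1$. By \eqref{polys}, $p$ divides
\[
5048\cdot1996500-163\cdot457353=3\cdot7\cdot19\cdot23\cdot43\cdot101\cdot251.
\]
This contradicts $p\equiv1\pmod3$.

\emph{Step 3: $P$ equals the cusp $0$.} Consider the map $X\times X\to J_e$ given by $(x,x')\mapsto2(x-(0))+(x'-P^\dagger)$. It vanishes at $(0,P^\dagger)$. It also vanishes at $(P,\oP)$, where its value is the image of $D_0$. The vector $v=e_{-4}-e_{-16}$ has $v_{1728}=1$, so by Step 2 these two pairs have the same reduction.

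Up to constants, the characters $\chi_v,\chi_{v'},\chi_{v''}$ pull back to $U_v(j)^{-2}z$, $U_{v'}(j)^{-2}$ and $U_{v''}(j)^{-2}$. By \eqref{polys}, one of the last two has non-zero derivative at $j=\infty$. So the map is a formal immersion there, and $P$ is a cusp. This is absurd.
\end{proof}

\begin{lemma}\label{cm}
For any prime $p\geq97$ other than $163$, quadratic CM points on $X_0(p)$ are not exceptional.
\end{lemma}
\begin{proof}
The endomorphism rings of $E$ and $E/C$ have class number at most 2, so their discriminants are prime to $p$. Hence $C=E[\mathfrak l]$ for a split prime $\mathfrak l\mid p$. Then $K$ is the CM field, the class number is 1, and $\oP=(E,E[\overline{\mathfrak l}])=wP$.
\end{proof}

\begin{corollary}\label{remaining}
If $P$ is exceptional, then $p>50000$, $p\equiv1\pmod{12}$, and $E$ has no CM. At each place above $p$, one of $P,\oP$ reduces to $C_0$ and the other to $C_\infty$. The image of $P-P^\dagger$ in $J_e$ is zero.
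\end{corollary}
\begin{proof}
By Proposition \ref{balanced}, $\nu(P)=\nu(P^\dagger)$. Suppose this lies strictly between $0$ and $1$. If $p$ is unramified in $K$, the position determines the chain, which is $0$ or $1728$. If $p$ ramifies, then $P$ and $\oP$ have the same invariant, and it lies in $\F_p$. In either case $P$ and $P^\dagger$ reduce to the same component, and Lemma \ref{chain} and Proposition \ref{criterion} give $P=P^\dagger$.

So $\nu(P)\in\{0,1\}$. Now apply Proposition \ref{criterion} and Lemmas \ref{line} and \ref{cm}.
\end{proof}

\section{Heights and the levels $p>50000$}\label{heights}

From now on $P$ is exceptional. Put
\[
u_0=\frac{2\pi}{\sqrt p}<0.0281,\qquad u^*=\frac{u_0^2}{u},\qquad \kappa=\frac6{p+1},\qquad \vartheta(u)=\sum_{m\geq1}e^{-um^2}.
\]
Recall that $1+2\vartheta(u)=\sqrt{\pi/u}\,(1+2\vartheta(\pi^2/u))$. The function $\sqrt u\,\vartheta(u)$ is decreasing: termwise for $u\geq1/2$, and by this formula for $u\leq1/2$. For a function $f$ of two points we write
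\[
f[Z]=\sum_{x,x'\in\{P,\oP\}}\bigl(f(x,x')-f(x,wx')\bigr).
\]
Functions on $Y=\Gamma_0(p)\backslash\mathbb H$ are evaluated at algebraic points by averaging over complex embeddings. Euler's constant is $\gamma$.

\subsection{The height pairing}
Put $\ell(\tau)=-\frac16\log\bigl(|\Delta(\tau)|(2\pi y)^6\bigr)$, where $y=\operatorname{Im}\tau$. On the standard fundamental domain,
\begin{equation}\label{ell}
|\ell(\tau)-\pi y/3+\log(2\pi y)|<0.02,\qquad \ell(\tau)\geq\max(-0.82,\ y-3.92).
\end{equation}
Normalise the stable Faltings height so that $2h(E)$ is $\ell(E)$ plus one sixth of the finite part of the height of $j(E)$. For $x=(E_x,C_x)$ put $h_x=h(E_x)+h(E_x/C_x)$.

If $x$ lies on $C_0$ at a proportion $\epsilon$ of the places above $p$, and on $C_\infty$ at the others, then Faltings' isogeny formula gives
\begin{equation}\label{faltings}
h(E_x/C_x)-h(E_x)=(\epsilon-\tfrac12)\log p.
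\end{equation}
So the curves underlying $P,\oP,wP,P^\dagger$ all have the same height $h/2$, where $h=h_P$. Put
\[
\fh(u)=h+\tfrac12\bigl(\log(pu/2)+\gamma\bigr),\qquad B=h+2.64-\tfrac12\log u_0 .
\]
Then $0<B-0.87\leq\fh(u_0)\leq B$.

Let $\langle x,x'\rangle$ be the N\'eron--Tate pairing of $x-(\infty)$ and $x'-(0)$, normalised as minus the arithmetic intersection number divided by the degree of the field. Let $i(x,x')$ be the sum of the finite intersection numbers, normalised likewise. Let $G(z,z')\sim-\log|z-z'|$ be the hyperbolic Green function on $Y$ of mean zero.

When two points coincide, we regularise all local terms with one tangent vector, as in \cite[II.5]{gz}. That is, we move the first point, add the logarithm of the absolute value of a fixed local parameter, and take the limit. The local decomposition of the pairing remains valid.

\begin{lemma}\label{pairing}
Let $x,x'$ be non-cuspidal points lying on $C_0$ or $C_\infty$ at all places above $p$. Let $\delta$ be the proportion of these places at which their components agree. Then
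\[
\langle x,x'\rangle+i(x,x')+G(x,x')=\kappa\Bigl(h_x+h_{x'}+c_0-\delta\,\tfrac{p+1}{p-1}\log p\Bigr),
\]
where $c_0<3.585$ depends only on $p$.
\end{lemma}
\begin{proof}
Let $\cE(\tau,s)=y^s+\cdots$ be the Eisenstein series of level one. By Kronecker's limit formula,
\[
\cE(\tau,s)=\tfrac3\pi\bigl(\tfrac1{s-1}+\ell(\tau)+c_1+O(s-1)\bigr),\qquad c_1=2\gamma+\log\tfrac\pi2-2\tfrac{\zeta'}{\zeta}(2)=2.7459\ldots
\]
The corresponding constant term for the cusp $0$ of $Y$ is
\[
\ell^0(z)=\frac{p\,\ell(z)-\ell(pz)}{p-1}+c_1-\frac{p\log p}{p+1}.
\]
As $z\to\infty$ we have $G(z,z')=\kappa(\ell^0(wz')-\log y-1)+o(1)$. So the archimedean intersection of $x-(\infty)$ and $x'-(0)$ is
\[
G(x,x')-\kappa\bigl(\ell^0(x)+\ell^0(wx')-1-c_2\bigr),
\]
where $c_2=\lim(\ell^0(iy)+\log y)=c_1-\log2\pi+\frac{\log p}{p-1}-\frac{p\log p}{p+1}$; compare \cite[II.2]{gz}.

The horizontal finite intersection is $i(x,x')-i(x,0)-i(wx',0)$. The function $j$ has polar divisor $(\infty)+p(0)$, so \eqref{faltings} gives
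\[
\kappa\ell^0(x)+i(x,0)=\kappa\Bigl(h_x+c_1-\tfrac{p\log p}{p+1}-\tfrac{p+1}{p-1}(\epsilon-\tfrac12)\log p\Bigr).
\]
The vertical correction is $-12\log p/(p-1)$ at places where $x$ lies on $C_0$ and $x'$ on $C_\infty$, and zero elsewhere. Adding these terms gives the formula, with $c_0=c_1+\log2\pi-1+2p\log p/(p^2-1)$.
\end{proof}

Let $\Hom(x,x')$ be the group of homomorphisms $\alpha:E_x\to E_{x'}$ with $\alpha(C_x)\subset C_{x'}$. Let $d(x,x')$ be the least degree of a non-zero element, or $\infty$ if there is none. Then $d(P,wP)=p$. Also $d(P,\oP)\geq p$, because isogenies of degree prime to $p$ preserve components. Put
\[
d=d(P,P^\dagger)\geq2.
\]

The elements $\alpha$ of degree $n$ define a symmetric correspondence $T_n$ commuting with $w$. For $p\nmid n$ it is the usual one. For $p\mid n$, each $\alpha$ kills $C_x$ or maps $E_x[p]$ into $C_{x'}$. Either condition defines a correspondence factoring through $X(1)$, and both together define $wT_{n/p}$. So $T_n=-wT_{n/p}$ on $J$. Hence $T_n$ acts on every newform by its $n$-th coefficient, and $\deg T_n=\sigma(n)+p\,\sigma(n/p)$.

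Put $F(u;x,x')=\sum_{n\geq1}e^{-un}\langle x,T_nx'\rangle$. This is a cusp form of weight 2 evaluated at $iu/2\pi$, and
\begin{equation}\label{F}
F(u;x,x')+\frac{u^*}uF(u^*;x,wx')=0,\qquad \int_{u_0}^\infty F(u)[Z]\,du=0.
\end{equation}
The first identity is the transformation under $w$. For the second, the operator $(1-w)\sum e^{-u_0n}T_n/n$ acts on a newform $f$ by $L(f,1)$. It therefore kills $J(\Q)\otimes\mathbb R$, by Theorem \ref{known}(i).

\subsection{Green functions}
We now replace $G$ by a non-negative kernel. View a point of $Y$ as a complex torus of area 1 with a subgroup of order $p$. Let $L(z,z')$ be the rank 4 lattice of homomorphisms of real tori respecting the subgroups. Write its elements as $\alpha(\xi)=a\xi+b\overline\xi$. Then $\det\alpha=|a|^2-|b|^2$, and we put $N(\alpha)=|a|^2+|b|^2$. With $\beta(x)=\int_1^\infty e^{-xt}\,dt/t$, define
\[
\mathcal K(u;z,z')=\frac14\sum_{\det\alpha\neq0}e^{-u\det\alpha}\beta(2u|b|^2),\qquad
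A(u;z,z')=\frac14\sum_{\operatorname{rank}\alpha=1}\beta(uN(\alpha)).
\]

By unfolding, the terms of determinant $n>0$ have mean value $\kappa(\deg T_n)e^{-un}/(2un)$ in $z$. Those of determinant $-n$ have a smaller mean. So $\mathcal K$ has mean $\kappa m(u)$, independent of $z'$, with $m(u)\leq\sum(\deg T_n)e^{-un}/(un)$. The logarithmic singularities cancel in
\[
W(u;z,z')=\mathcal K(u;z,z')-\sum_{n\geq1}e^{-un}G(z,T_nz')-\kappa m(u).
\]
As a function of $z$, it is smooth and integrable, with mean zero.

An element of rank one is an integer multiple of a map with a given primitive kernel vector and primitive image vector. It respects the subgroups if and only if $p$ divides the multiplier or one of the two vectors spans its subgroup modulo $p$. Writing $\cE^\pm(z)=\cE(pz,s)\pm\cE(z,s)$, we obtain
\[
A=\frac1{4\pi i}\int_{(2)}\frac{\Gamma(s)}s\Bigl(\frac2u\Bigr)^s\,\frac{\zeta(2s)}2
\Bigl(\frac{\cE^+(z)\cE^+(z')}{p^s+1}-\frac{\cE^-(z)\cE^-(z')}{p^s-1}\Bigr)ds.
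\]
Move the contour to $\operatorname{Re}s=3/4$, and let $\rho$ be the contribution of the pole at $s=1$. Then $A-\rho$ is integrable with mean zero, since the Eisenstein series on that line are. The function $\rho$ has constant Laplacian. If $h_x=h_{x'}=h$, the limit formula gives
\begin{equation}\label{rho}
\rho(u;x,x')\leq\frac\kappa{2u}\Bigl(2h+3.47-\log u-\frac{p\log p}{p+1}\Bigr).
\end{equation}

\begin{lemma}\label{green}
The function $V=W+A-\rho$ satisfies $V(u;z,z')+\frac{u^*}uV(u^*;z,wz')=0$. Moreover $\int_{u_0}^\infty W(u)[Z]\,du=-R$, where $z_1,z_2$ are the complex points of $Z$ and
\[
R=\frac{u_0}{4\pi i}\int_{(3/4)}\frac{\Gamma(s)}{s(1-s)}\Bigl(\frac2{u_0}\Bigr)^s\,\frac{\zeta(2s)\bigl(\cE^-(z_1)+\cE^-(z_2)\bigr)^2}{p^s-1}\,ds.
\]
\end{lemma}
\begin{proof}
An integrable function on $Y$ with constant Laplacian and mean zero vanishes. Indeed, integrability removes the linear and exponentially growing terms of its Fourier expansions. Stokes' theorem then shows that it is harmonic, so it is bounded and hence constant.

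As a function of $z$, the norm $N=N(\alpha)$ has hyperbolic Laplacian $2N$ and squared gradient $N^2-(\det\alpha)^2$. So $e^{-u\det\alpha}\beta(2u|b|^2)$ has Laplacian $(2u|a|^2-1)e^{-uN}$. Up to a constant, the Laplacian of $V$ is therefore
\[
\Psi(u;z,z')=\frac14\sum_{\alpha\in L(z,z')}(2u|a|^2-1)e^{-uN(\alpha)}.
\]
The lattice $L(z,z')$ has covolume $p/4$. Its dual is $\frac2{\sqrt p}L(z,wz')$, up to the isometry $b\mapsto-b$. With $\Theta(u)=u\sum e^{-uN(\alpha)}$, Poisson summation gives
\[
\Psi(u;z,z')=-\frac{u^*}u\Psi(u^*;z,wz'),\qquad\Theta(u;z,z')=\Theta(u^*;z,wz').
\]
This proves the first claim.

For the second, take $Z-wZ$ as second argument. Let $R(z)$ be the Mellin integral for $\int_{u_0}^\infty A\,du$, moved to $\operatorname{Re}s=3/4$, so that $R=R(z_1)+R(z_2)$. The residue crossed is a multiple of $\cE^-(z)|_{s=1}$, which is harmonic. So $\int_{u_0}^\infty W\,du+R(z)$ is integrable with mean zero, and has Laplacian $\int_{u_0}^\infty\Psi\,du$.

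Now $2|a|^2=N+\det\alpha$. The terms with $\det\alpha$ cancel, because $Z-wZ$ is stable under complex conjugation. Thus $\Psi=-\frac14\partial_u\Theta$, and the Laplacian equals $\frac14\Theta(u_0;z,Z-wZ)=0$.
\end{proof}

\begin{lemma}\label{R}
We have $|R|\leq0.115B+1.31\sqrt B$.
\end{lemma}
\begin{proof}
Write $\cE^-(z_1)+\cE^-(z_2)=\sum_{k=1}^4\pm\cE(\tau_k,s)$, with the $\tau_k$ in the fundamental domain. Since $\sum\ell(\tau_k)\leq4h$, \eqref{ell} gives $\sum y_k\leq4B$.

Write $\zeta(2s)\cE(\tau,s)=\zeta(2s)y^s+r(\tau,s)$. Compare each row of the lattice sum with its integral. For $\operatorname{Re}s=3/4$ this gives
\[
|r(\tau,s)|\leq\frac{\Gamma(\frac12)\Gamma(\frac14)}{\Gamma(\frac34)}|\zeta(2s-1)|\,y^{1/4}+\tfrac43\zeta(\tfrac32)|s|\,y^{-3/4}\leq19|s|\,y^{1/4}.
\]
Here we used the Euler--Maclaurin bound $|\zeta(2s-1)|\leq|s|/|2s-1|+|2s-1|\leq\frac83|s|$.

On the same line $|\zeta(2s)|^{-1}\leq2.18$ and $|\frac{u_0}2(2/u_0)^s/(p^s-1)|\leq1.04\cdot10^{-4}$. Also, by Gauss' formula for the arithmetic-geometric mean,
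\[
\frac1{2\pi}\int\Bigl|\frac{s\,\Gamma(s)}{s-1}\Bigr|\,|ds|\leq\frac{\Gamma(11/4)}{2\pi}\int\frac{|ds|}{|s^2-1|}=\frac{\Gamma(11/4)}{2\,\mathrm{AGM}(1/4,7/4)}<1.
\]
Expand the square in $R$. By concavity, the terms with two factors $r$ contribute at most $1.31\sqrt B$, and those with one contribute at most $0.0844B$.

Up to sign, each remaining term is $\frac{u_0}2\sum_{n,m\geq1}g\bigl(u_0p^nm^2/(2y_ky_l)\bigr)$, where $g(x)=x^{-1}\int_0^x\beta$. The function $g$ decreases and $\int_0^\infty g(t^2)\,dt=2\sqrt\pi$. So this term is at most $\sqrt{2\pi u_0y_ky_l}/(\sqrt p-1)$. These terms total at most $0.0303B$.
\end{proof}

\subsection{Local intersection numbers}
For $x'\in\{P,\oP,wP,P^\dagger\}$, define $\Phi^\circ_{x'}$ and $\Phi_{x'}$ by
\begin{equation}\label{Phi}
\mathcal K(u;P,x')+\sum_{n\geq1}e^{-un}i(P,T_nx')=\Phi^\circ_{x'}(u)-\fh(u)\,\vartheta\bigl(d(P,x')u\bigr)
\end{equation}
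and $\Phi_{x'}(u)=\Phi^\circ_{x'}(u)+A(u;P,x')$.

\begin{lemma}\label{local}
\begin{enumerate}
\item[(i)] Each $\Phi^\circ_{x'}$ is a non-negative superposition of functions $e^{-cu}$ with $c\geq1$.
\item[(ii)] The function $\Phi^\circ_{\oP}$ is a non-negative superposition of functions $\vartheta(cu)$ with $c\geq1$ and $e^{-cu}$ with $c\geq p$.
\item[(iii)] If $u'\leq u\leq1$, then $u\,\Phi_P(u)\leq1.001\,u'\Phi_P(u')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $L_\infty=\Hom(P,x')$. We describe the contribution of each place.

At a place of potentially good reduction, the reductions of $P$ and $x'$ have smooth deformation spaces, with coordinates $t$ and $t'$. This also holds above $p$, where the reduction is ordinary. On their product, $T_n$ is the sum of the divisors $f_\alpha=0$ on which the isogenies $\pm\alpha$ of degree $n$ lift (cf.\ \cite[III]{gz}). Let $L_k$ be the lattice $\Hom(P,x')$ formed modulo the $k$-th power of the maximal ideal. The $\alpha\notin L_\infty$ then contribute a positive multiple of $\sum_k\sum_{\alpha\in L_k\setminus L_\infty}e^{-u\deg\alpha}$.

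If both points reduce to the same cusp, with Tate parameters $q,q'$, the local equations are $q^a-q'^b$ with $ab=n$. If they reduce to different cusps, only multiples $n$ of $p$ contribute.

At an archimedean place, the $\alpha\notin L_\infty$ contribute
\[
\frac14\int_1^\infty\sum_\alpha e^{-uQ_t(\alpha)}\frac{dt}t,\qquad Q_t(\alpha)=|a|^2+(2t-1)|b|^2\geq|\det\alpha|.
\]
Elements of rank one are included in $\Phi_{x'}$ and omitted from $\Phi^\circ_{x'}$.

Now let $\pm\alpha\in L_\infty$ have degree $n$. Give $\Omega=\Omega^1(\text{cusps})$ the integral structure generated by $dt$ or $dq/q$, and the metric $\|dz\|=\operatorname{Im}z$. Let $\partial$ be the derivation dual to the generator. The regularised contribution of $\pm\alpha$ to \eqref{Phi} is $e^{-un}$ times
\[
-\widehat{\deg}\,\Omega|_P-\tfrac12\bigl(\log(un/2)+\gamma\bigr)-\sum_{v\nmid\infty}\log|\partial f_\alpha|_v .
\]
The Kodaira--Spencer map $\omega^{2}\to\Omega$ is an isometric isomorphism, except that it is $p$ times an isomorphism along $C_0$. So $\widehat{\deg}\,\Omega|_P=h+\frac12\log p$.

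At good places away from $p$, Kodaira--Spencer also identifies $\partial f_\alpha$, up to a unit, with the action $\alpha^*$ on invariant differentials. Above $p$, Serre--Tate coordinates give the same result, with an extra factor $p$ if $P$ lies on $C_0$ and $x'$ on $C_\infty$. At cusps, the Tate equations give $|\partial f_\alpha|_v\leq|\alpha^*|_v$. The two curves have equal Faltings height, so $-\sum\log|\alpha^*|_v=\frac12\log n$. The displayed quantity is thus $-\fh(u)$ plus a non-negative constant. This proves (i).

For (ii), group the multiples of each primitive lattice vector. At cusps, factor $q^{ma}-q'^{mb}$ into homogeneous cyclotomic polynomials. All other terms have degree at least $p$.

For (iii), we have $L_\infty=\Z$, and the non-negative constants come only from cusps. Including them, a cuspidal place contributes a positive multiple of
\[
\mu(u)=\sum_{a,b\geq1}\min(a,b)e^{-uab}=\sum_{a\geq1}a\coth(ua/2)e^{-ua^2}.
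\]
The function $u\mu(u)$ decreases termwise.

The other contributions have the form $\sum_{\alpha\in L\setminus\Z}e^{-uQ(\alpha)}$, where $1$ is primitive in $L$ and $Q(1)=1$. Apply Poisson summation to each coset of $\Z$. For $u\leq1$, up to a factor $1\pm0.0002$, the sum equals $\sqrt{\pi/u}\sum\vartheta(u\overline Q(\alpha))$. Here $\alpha$ runs over the primitive vectors of $L/\Z$, and $\overline Q$ is the quotient norm. Since $\sqrt u\,\vartheta(u)$ decreases, (iii) follows.
\end{proof}

\subsection{The inequality}
Put $\theta_0=\sqrt{\pi/u_0}>10.57$.

\begin{proposition}\label{budget}
We have $\Phi_{\oP}(u_0)\leq(1.002+\vartheta(du_0))B$, and $u\,\Phi_P(u)\leq1.4\,u_0^{2/3}B$ for $u_0\leq u\leq1$.
\end{proposition}
\begin{proof}
Every point $x''$ of $T_nx'$ has $h_{x''}\leq h+\log n$. So Lemma \ref{pairing} gives
\[
\Phi_{x'}(u)-\fh(u)\vartheta(d(P,x')u)\leq(V-F)(u;P,x')+\mathcal B,
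\]
where
\[
\mathcal B=\rho+\kappa\sum_{n\geq1}(\deg T_n)\,e^{-un}\Bigl(2h+c_0+\log n+\frac1{un}\Bigr).
\]
Let $u_0^{4/3}\leq u\leq u_0^{2/3}$. The transformation law of Dedekind's $\eta$-function and its derivatives give
\[
\sum\sigma(n)e^{-un}\leq\frac{\zeta(2)}{u^2}-\frac1{2u}+\frac1{24},\qquad
\sum\sigma(n)e^{-un}\Bigl(\frac{un}2+\frac1{un}\Bigr)\leq\frac{2\zeta(2)}{u^2}.
\]
Combine these with \eqref{rho} and $\log n\leq\log(2/u)+un/2-1$. As $u<0.093$ and $pu>400$, the terms $1/24$ and $p\,\sigma(n/p)$ cost less than a factor $1.001$. We obtain
\[
\mathcal B\leq1.001\,\frac{u^*}{2u}\Bigl(B+\frac12\log\frac{u_0}u\Bigr).
\]

Now add the inequality for $(u,x')$ to $u^*/u$ times the one for $(u^*,wx')$. The terms $V-F$ cancel, by \eqref{F} and Lemma \ref{green}, and we discard $\Phi_{wx'}\geq0$. Taking $x'=\oP$ and $u=u_0$ gives the first claim.

Next take $x'=P$ and $u=u_1=u_0^{4/3}$, and put $\eta=\frac16\log(1/u_0)<B$. Then $\fh(u_1)\leq B-\eta$ and $\fh(u_1^*)\leq B+\eta$. Using the transformation law for $\vartheta(u_1)+\frac12$, we get
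\[
\Phi_P(u_1)\leq0.501\,u_0^{-2/3}\bigl(\sqrt\pi\,(B-\eta)+B+\eta\bigr)\leq1.39\,u_0^{-2/3}B.
\]
The second claim follows from Lemma \ref{local}(iii).
\end{proof}

\begin{lemma}\label{frobenius}
We have $(1.88+\vartheta(du_0))B\geq0.66/u_0$.
\end{lemma}
\begin{proof}
Let $q\neq p$ be prime, and let $i_q$ denote the intersection above $q$. By the Eichler--Shimura relation, the reduction of $Z$ modulo $q$ is contained in that of $T_qZ$. These divisors are disjoint on the generic fibre, so
\[
i_q(P,T_qP)+i_q(P,T_q\oP)\geq\log q.
\]

The places above $q$ contribute at least $i_q(P,T_q\oP)e^{-u_0q}$ to $\Phi_{\oP}(u_0)$. They contribute at least $0.499\,\theta_0\,i_q(P,T_qP)e^{-u_0q}$ to $\Phi_P(u_0)$. Indeed, if $\deg\alpha=q$, the coset $\alpha+\Z$ has at most two elements of degree $q$, and the sum of $e^{-u_0\deg}$ over it is at least $0.999\,\theta_0e^{-u_0q}$. At cusps, use $\mu(u_0)\geq\theta_0$. By Proposition \ref{budget},
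\[
\sum_{q\neq p}e^{-u_0q}\log q\leq(1.88+\vartheta(du_0))B.
\]
By \cite[Theorems 4 and 18]{rs}, $\sum_{q\leq x}\log q\geq0.97x-2.06\sqrt x$ for all $x>0$. Partial summation shows that the left side is at least $0.66/u_0$.
\end{proof}

We shall use the bound
\begin{equation}\label{theta}
2\vartheta(nu_0)+1\leq1.01\,\theta_0/\sqrt n\qquad(n\leq64),
\end{equation}
which holds because $64u_0<1.8$.

\begin{proposition}\label{small}
We have $d\leq64$.
\end{proposition}
\begin{proof}
Suppose $d\geq65$. Lemma \ref{frobenius} and \eqref{theta} give $B\geq11.4$.

Sum Lemma \ref{pairing} over $x\in Z$ and over $T_n(Z-wZ)$. The right side cancels, because $h_{wx}=h_x$ and $Z$ has one point on each component. So \eqref{F} and Lemma \ref{green} give
\[
\int_{u_0}^\infty\Bigl(\mathcal K(u)+\sum_{n\geq1}e^{-un}i(\,\cdot\,,T_n\,\cdot\,)\Bigr)[Z]\,du=-R.
\]
Insert \eqref{Phi} and discard the terms of favourable sign:
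\begin{equation}\label{key}
\int_{u_0}^\infty\fh(u)\bigl(\vartheta(u)-\vartheta(pu)-\vartheta(du)\bigr)du\leq\int_{u_0}^\infty(\Phi^\circ_P+\Phi^\circ_{\oP})\,du+\frac{|R|}2.
\end{equation}
Let $S=\sum_{m\geq1}e^{-u_0m^2}/m^2$, so that $S\geq1.361$. The bracket on the left is positive and $\fh$ increases. So the left side is at least $(B-0.87)(S-0.026)$.

By Lemma \ref{local}(i), $\int_1^\infty\Phi^\circ_P\leq\Phi_P(1)$. Proposition \ref{budget} then gives
\[
\int_{u_0}^\infty\Phi^\circ_P\,du\leq1.4\,u_0^{2/3}\bigl(1+\log(1/u_0)\bigr)B\leq0.592B.
\]

Put $r=2S/(\theta_0-1)$. We claim that $\int_{u_0}^\infty f\leq rf(u_0)$ for each function $f$ in Lemma \ref{local}(ii). If $c\geq1/r$, and in particular if $c\geq p$, this holds termwise. If $1\leq c\leq1/r$, the integral of $\vartheta(cu)$ is at most $S/c$, while $2c\,\vartheta(cu_0)\geq\theta_0\sqrt c-c\geq\theta_0-1$. This proves the claim. By Proposition \ref{budget} and \eqref{theta},
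\[
\int_{u_0}^\infty\Phi^\circ_{\oP}\,du\leq\frac{1.004+1.01\,\theta_0/8}{\theta_0-1}\,SB\leq0.245\,SB.
\]

Since $B\geq11.4$ and $S\geq1.361$, inequality \eqref{key} now gives $|R|/2\geq0.30B$. But Lemma \ref{R} gives $|R|/2\leq0.26B$.
\end{proof}

\section{The remaining $\Q$-curves}\label{special}

We are left with the case in which $\Hom(P,P^\dagger)$ is generated by a cyclic isogeny $\psi$ of degree $2\leq d\leq64$. Its kernel is defined over $K$.

\begin{lemma}
The invariant $j(E)$ is integral.
\end{lemma}
\begin{proof}
This is Mazur's argument \cite{mazur78}. Suppose not. After applying $w$, we may assume that $P$ reduces to $\infty$ at a prime above some $q$. So does $P^\dagger$, as $p\nmid d$.

The annihilator of $I_e$ in $\mathbb T$ is non-zero and saturated, so it contains some $t\notin q\mathbb T$. By Corollary \ref{remaining}, $t(P-P^\dagger)=0$. The cotangent space of the N\'eron model of $J$ is $S_2(\Gamma_0(p),\Z)$, which is dual to $\mathbb T$. Hence $x\mapsto t(x-(\infty))$ is a formal immersion at $\infty$ in characteristic $q$. So $P=P^\dagger$, a contradiction.
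\end{proof}

Thus $2h(E')=\ell(E')$ for every curve $E'$ isogenous to $E$.

\begin{proposition}\label{imaginary}
The field $K$ is not imaginary.
\end{proposition}
\begin{proof}
Suppose it is. Let $\tau,\tau'$ be the reduced periods of the curves underlying $P,P^\dagger$, with imaginary parts $y,y'$. Both embeddings give the same value of $\ell$, so $\ell(\tau)=\ell(\tau')=h$.

Suppose $yy'>d$, and scale both lattices to area 1. The image under $\psi$ of a shortest vector has squared length $d/y<y'$. So it is $a$ times a shortest vector, where $d=ab$. Hence $y'=ay/b$, $y>b$ and $y'>a$.

If $a\neq b$, then $|y-y'|>1$, and \eqref{ell} gives $\ell(\tau)\neq\ell(\tau')$. If $a=b$, the quotient of $E$ by the subgroup of order $a$ in $\ker\psi$ is defined over $K$ and has period $a\tau$. By \eqref{ell}, $\ell(a\tau)-\ell(\tau)>\log a$, which contradicts Faltings' isogeny inequality.

So $\min(y,y')\leq\sqrt d$, and \eqref{ell} gives $h\leq1.05\sqrt d-2$. By Lemma \ref{frobenius} and \eqref{theta},
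\[
0.66\leq u_0\Bigl(1.38+\frac{0.505\,\theta_0}{\sqrt d}\Bigr)\Bigl(1.05\sqrt d+0.64-\frac12\log u_0\Bigr).
\]
The right side is increasing in $u_0$ and convex in $\sqrt d$. At $u_0=0.0281$ it is less than $0.63$ for both $d=2$ and $d=64$. This is a contradiction.
\end{proof}

\begin{proposition}\label{real}
The field $K$ is not real.
\end{proposition}
\begin{proof}
Suppose it is, and fix a real embedding. At a non-CM real point of $Y$, the subgroup is an eigenline of complex conjugation. So the point is represented by $\delta/2+it$ for a unique pair $(\delta,t)$ with $\delta\in\{0,1\}$ and $t>0$.

For an odd prime $r\neq p$, the real points $r$-isogenous to $(\delta,t)$ are $(\delta,rt)$ and $(\delta,t/r)$, one for each eigenline. The real points 2-isogenous to $(0,t)$ are $(0,2t)$, $(0,t/2)$ and $(1,t/2)$. The only one 2-isogenous to $(1,t)$ is $(0,2t)$.

Put $\ell_\delta(t)=\ell(\delta/2+it)$ and $\varphi(\delta,t)=\ell_\delta(pt)-\ell_\delta(t)$. We claim that $\varphi$ is strictly increasing in $t$. The function $g(t)=t\ell_\delta'(t)$ is within $0.7$ of $\pi t/3-1$ for $t\geq1/2$, and it changes sign under $t\mapsto1/(4^\delta t)$. This gives $g(pt)>g(t)$ when $t$ and $pt$ lie on the same side of $1/2$. It also does so otherwise, since then $pt>100$ or $1/(4t)>100$. The claim follows.

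Consider the points $x\in X(K)$ joined to $P$ by an isogeny of degree prime to $p$. By \eqref{faltings} and integrality, they satisfy $\varphi(x)+\varphi(\overline x)=0$, that is,
\begin{equation}\label{phi}
\varphi(x)=\varphi(x^\dagger).
\end{equation}
Choose such an $x\neq x^\dagger$ with $n=d(x,x^\dagger)$ minimal. For a prime $r\mid n$, let $x\to x_r$ be the initial $r$-isogeny of $x\to x^\dagger$. The operation $\dagger$ turns $x\to x^\dagger$ into its dual up to sign, so $x_r^\dagger\to x^\dagger$ is the final $r$-isogeny. If $r^2\mid n$, then $d(x_r,x_r^\dagger)=n/r^2$. By minimality, $n$ is squarefree or the square of a prime.

Suppose $n$ is squarefree with an odd prime factor $r$. The isogenies $x\to x_r$ and $x_r^\dagger\to x^\dagger$ have corresponding kernels, so they multiply $t$ by the same factor. By monotonicity, \eqref{phi} cannot hold for both $x$ and $x_r$. If $n=r^2$ with $r$ odd, then $x$ and $x^\dagger$ are the two real neighbours of $x_r$, which again contradicts monotonicity.

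So $n\in\{2,4\}$, and by monotonicity the two points have different $\delta$. One of them is then $(1,t/2)$, and the other is $(0,ct)$ with $c\in\{2,\frac12,1\}$. By \eqref{phi}, the function $t\mapsto\ell_0(ct)-\ell_1(t/2)$ takes the same value at $t$ and $pt$.

Let $k(t)$ be Legendre's modular function at $it$. It decreases from $1$ to $0$ and satisfies $k(1/t)=1-k(t)$. By the classical product formulas, for $c=2,\frac12,1$ our function is, up to an additive constant,
\[
-\tfrac12\log k,\qquad-\tfrac12\log(1-k),\qquad-\tfrac16\log\bigl(k(1-k)\bigr).
\]
The first two are injective. The third forces $pt=1/t$, so that $E$ has CM, contrary to Corollary \ref{remaining}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $p\geq137$, Corollary \ref{remaining} and Propositions \ref{small}, \ref{imaginary} and \ref{real} exclude exceptional points.

For $p\leq19$ the genus is at most 1. There is then a degree 2 map to $\mathbb P^1$ over $\Q$ other than the quotient by $w$, and it gives infinitely many exceptional points. By \cite{bn}, exceptional points exist for $p=23,29,31,41$ and not for $p=47,59,71$. By \cite{box}, they exist for $p=37,43,73$ and not for $p=53,61,67$. By \cite{nv}, there are none for $p=79,83,89,101,131$.

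For $p=97,103,107,109,113,127$, all quadratic points are CM by \cite{akmnov}, apart from one pair coming from $X_0(103)^+(\Q)$. Lemma \ref{cm} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Curves with CM are $\Q$-curves, so suppose $E$ has no CM. Let $p\geq47$ with $p\neq73$, and let $C$ be a $K$-rational subgroup of order $p$. The point $(E,C)$ is not rational by \cite{mazur78}. By Theorem \ref{main}, $E/C$ is therefore isomorphic over $\overline\Q$ to the conjugate of $E$.

If $N$ had two such prime factors, equal or not, some curve $K$-isogenous to $E$ would have two distinct subgroups of prime order with isomorphic quotients. This forces CM.
\end{proof}

\end{document}
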